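\documentclass[11pt,a4paper]{article}
\usepackage[margin=1.2in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}
\newtheorem*{thmA}{Theorem}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{cnd}{Condition}
\newcommand{\R}{\mathbb R}
\newcommand{\cN}{\mathcal N}
\newcommand{\cT}{\mathcal T}
\newcommand{\cK}{\mathcal K}
\newcommand{\cC}{\mathcal C}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\var}{\mathrm{var}}

\begin{document}
\title{Stretched exponential mixing of a hard-ball gas of any density\\ via one thermostatted particle}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider $N$ identical elastic hard balls on a torus of dimension $d\ge2$. A heat bath acts on one of them, through kicks that may be arbitrarily rare and weak. On each connected component of the configuration space, and from almost every initial state, the law of the gas converges in total variation to the Gibbs measure. The rate is stretched exponential for all but finitely many diameters, and at least polynomial for the others. The density is unrestricted. The proof is based on quantitative controllability and makes no use of hyperbolicity.
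\end{abstract}

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

The purpose of this paper is to prove that a heat bath acting on a single particle brings a whole gas of hard balls to equilibrium, and to bound the time this takes. Lykov and Malyshev \cite{LM17} proposed a version of Boltzmann's ergodic hypothesis according to which memoryless contact with the environment through one particle should suffice for ergodicity. They established it for almost all quadratic Hamiltonians. We treat Boltzmann's own model. Here the dynamics is discontinuous, the collision partners change in time, and at high density most balls may never touch the one that feels the noise.

\subsection{Review on hard-ball gases and local heat baths}

The ergodic theory of deterministic hard balls goes back to Sinai \cite{Sinai}. Sim\'anyi \cite{Sim} proved that, on the torus and with connected configuration space, the flow is Bernoulli once the trivial integrals are fixed. This theory gives no rates. Exponential mixing has recently been obtained for Sinai billiards with spherical scatterers in dimension three \cite{CCL}, but the survey \cite{DL} describes the statistical properties of many-ball systems as wide open. For dense gases in a box, Smirnov \cite{Smi} has excluded additional first integrals that are polynomial in the momenta.

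Heat baths acting by random impulses appear in Bergmann and Lebowitz \cite{BL}, and are known in molecular dynamics through the Andersen thermostat \cite{And}. When all velocities are thermostatted, convergence is well understood; see \cite{EL,BE}, and \cite{DFZ} for Langevin dynamics with specular reflection. When only a few are, results are available for linear systems \cite{LM15,LM17,LM18} and for networks of oscillators with smooth forces on a fixed graph \cite{CEHR}. For billiards driven by thermostats, see \cite{EJ,Yar}; the moving particles in those models do not collide with each other. We know of no earlier rate of convergence for a gas of arbitrarily many hard balls in which all but one follow Newton's laws.

\subsection{Review on controllability methods}

Replacing the noise by a control is a standard way to bound transition probabilities from below. If the controls reach a set of positive measure, Sard's theorem gives a point at which the endpoint map is a submersion, and a local minorization follows \cite{AKSS,Sh}. Mertz, Nersesyan and Rissel \cite{MNR} apply this scheme to constrained non-smooth systems, requiring smoothness only near one state. Our minorization is obtained in this way, along one controlled trajectory that avoids the singularities. To find that trajectory we use Krener's maximal rank argument \cite{Kre}.

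In \cite{Sh,MNR}, the global part of the argument combines a Lyapunov function with forward controllability. Neither is at hand for hard balls. We prove instead a weak Poincar\'e inequality \cite{RW,GW} in time-averaged form (cf.~\cite{AAMN}), by a path comparison in the spirit of \cite{DS}. The paths may follow the flow both forward and backward in time. This allows us to displace one ball while the chaotic motion of the others cancels exactly.

\subsection{Overview of the manuscript}\label{s:overview}

Let $d\ge2$, $N\ge2$ and $\sigma\in(0,1/2)$. Consider $N$ balls of unit mass and diameter $\sigma$ on $\mathbb T^d=\R^d/\mathbb Z^d$, with centres $x_i$ and velocities $v_i$. The \emph{gaps} are
\[
g_{ij}(x)=\operatorname{dist}(x_i,x_j)-\sigma,\qquad g=\min_{i<j}g_{ij}.
\]
Fix any connected component $\Omega$ of $\{g>0\}$. On $M=\Omega\times\R^{dN}$, the Gibbs measure is the probability measure $\mu$ with density proportional to $e^{-H}$, where $H=|v|^2/2$. The balls move freely and collide elastically. At the times of a Poisson process of rate $\lambda>0$, the first ball receives the kick
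\begin{equation}\label{e:kick}
v_1\longmapsto av_1+\sqrt{1-a^2}\,\xi .
\end{equation}
Here $a\in[0,1)$ is fixed, and the $\xi$ are independent standard Gaussian vectors. The case $a=0$ is the Andersen thermostat. Let $P_t(z,\cdot)$ be the transition function, which is defined for almost every $z=(x,v)$, and put
\begin{equation}\label{e:beta}
\beta(t)=\int_M\|P_t(z,\cdot)-\mu\|_{\var}\,\mu(\mathrm dz).
\end{equation}

\begin{thmA}
There is a finite set $\mathcal S\subset[1/N,1/2)$, depending only on $N$ and $d$, such that the following holds for all $\sigma,\Omega,\lambda,a$ as above, with suitable $\alpha,c,C>0$ and all $t\ge1$.
\begin{itemize}
\item[(a)] For every $\sigma$, one has $\beta(t)\le Ct^{-\alpha}$. Every absolutely continuous initial law converges to $\mu$ in total variation, and $\mu$ is the only absolutely continuous stationary measure.
\item[(b)] If $\sigma\notin\mathcal S$, then $\beta(t)\le Ce^{-ct^\alpha}$. Moreover, there is $V\in L^1(\mu)$ such that
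\[
\|P_t(z,\cdot)-\mu\|_{\var}\le V(z)\,e^{-ct^\alpha}\qquad\text{for almost every }z .
\]
\end{itemize}
\end{thmA}

Each component $\Omega$ is invariant, so one has to be fixed. Some initial states must be excluded, because the dynamics is undefined at multiple collisions. We do not track the dependence of $\alpha,c,C$ on $N$, and we do not decide whether the true rate is exponential.

The theorem is deduced from two properties: an observability inequality for the deterministic flow, and a local minorization. Both follow from one estimate, Proposition~\ref{p:key}, whose proof has three ingredients.
\begin{itemize}
\item Kicks conjugated by short pieces of the flow move ball 1 and nothing else.
\item A group of balls that can be moved in this way is translated rigidly until it nearly touches another ball. One collision then gives control of that ball too. If control of the group is lost on the way, an induction hypothesis shows that control of some other ball has been gained.
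\item Clusters of nearly touching balls with nearly equal velocities are broken up by a suitable hit.
\end{itemize}
At speeds up to $R$, each step costs only a power of $R$. Since $\mu$ has Gaussian tails, this gives the stretched exponential rate.

\subsection*{Organization}
Section~\ref{s:abstract} states two conditions for mixing and derives the rates from them. Section~\ref{s:balls} verifies the conditions for hard balls; the controllability argument is in Section~\ref{s:control}. Three geometric facts about the configuration space are proved in Appendix~\ref{s:app}.

\subsection*{Notations}
The norm of $L^2(\mu)$ is $\|\cdot\|$, and $\|\nu-\nu'\|_{\var}=\sup_\Gamma|\nu(\Gamma)-\nu'(\Gamma)|$. The letters $c,C$ denote positive constants whose values may vary from line to line. For a set $J$ of balls, $E_J\subset\R^{2dN}$ is the subspace of the variables $z_j=(x_j,v_j)$, $j\in J$, and $E_j=E_{\{j\}}$. Finally, $B(z,\delta)=\{y\in M:|y-z|\le\delta\}$.

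\section{Mixing via observability and minorization}\label{s:abstract}

This section concerns a general measure-preserving flow interrupted by random jumps. The conditions are given in Section~\ref{s:frame}, the result in Section~\ref{s:result}, and its proof in Section~\ref{s:proof}.

\subsection{Abstract framework}\label{s:frame}

Let $\Phi_t$ be a measurable flow preserving a probability measure $\mu$ on a standard Borel space $M$, and let $U_tf=f\circ\Phi_t$. Let $K$ be a Markov kernel that is reversible for $\mu$. Assume that, for some orthogonal projection $\Pi$ and some $\kappa>0$,
\begin{equation}\label{e:K}
\langle(1-K)f,f\rangle\ge\kappa\|(1-\Pi)f\|^2,\qquad \|(1-K)f\|\le\|(1-\Pi)f\| .
\end{equation}
The process follows $\Phi_t$ and jumps according to $K$ at rate $\lambda$. Its semigroup $P_t$ preserves $\mu$, and its generator is that of $U_t$ minus $\lambda(1-K)$. Define $\beta$ by \eqref{e:beta}, and set
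\[
\cN(f)^2=2\int_\R\|(1-\Pi)U_sf\|^2e^{-|s|}\dd s .
\]
Let $\theta(R)$ be one of the two functions $1/R$ and $e^{-R/2}$.

\begin{cnd}[Observability]\label{c:1}
There are $C,k>0$ such that, for all $R\ge2$ and all bounded $f$,
\[
\|f-\mu(f)\|^2\le CR^k\cN(f)^2+C\theta(R)\|f\|_\infty^2 .
\]
\end{cnd}

\begin{cnd}[Local minorization]\label{c:2}
There are $t_*>0$, $\varepsilon\in(0,1]$ and sets $A_0,B_0$ of positive measure such that $P_{t_*}(z,\cdot)\ge\varepsilon\mu(\cdot\cap B_0)$ for almost every $z\in A_0$.
\end{cnd}

\subsection{Main result}\label{s:result}

\begin{thm}\label{t:abstract}
Under Conditions~\ref{c:1} and~\ref{c:2}, there are $\alpha,c,C>0$ such that $\beta(t)\le C\theta(ct^\alpha)$ for $t\ge1$.
\end{thm}

\subsection{Proof of the main result}\label{s:proof}

\subsubsection{Decay of correlations}

Put $r(t)=\sup_{\|f\|_\infty\le1}\|P_tf-\mu(f)\|$. This function is non-increasing.

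\begin{lem}\label{l:decay}
Condition~\ref{c:1} alone implies that $r(t)^2\le C\theta(ct^{1/(k+2)})$ for $t\ge1$.
\end{lem}

\begin{proof}
Let $\mu(f)=0$ and $\|f\|_\infty\le2$. Write $f_t=P_tf$, $h(t)=\|f_t\|^2$ and $D(t)=\|(1-\Pi)f_t\|$. As $U_t$ is unitary, \eqref{e:K} gives $h'\le-2\lambda\kappa D^2$. Duhamel's formula
\[
f_{t+s}=U_sf_t-\lambda\int_0^sU_{s-u}(1-K)f_{t+u}\dd u
\]
holds for all $s\ge-t$, and it implies
\[
\|(1-\Pi)U_sf_t\|\le D(t+s)+\lambda\Bigl|\int_0^sD(t+u)\dd u\Bigr| .
\]
Let $t\ge R$. We use this bound for $|s|\le R$ and the trivial bound for $|s|>R$, and obtain
\[
\cN(f_t)^2\le C\int_{t-R}^{t+R}D^2+Ce^{-R}\le C\bigl(h(t-R)-h(t+R)\bigr)+Ce^{-R}.
\]
By Condition~\ref{c:1}, with $A=CR^k\ge1$,
\[
h(t+R)\le h(t)\le A\bigl(h(t-R)-h(t+R)\bigr)+C\theta(R).
\]
Iteration gives $h(2mR)\le4(1+1/A)^{-m}+C\theta(R)$. Taking $m=\lceil AR\rceil$, we find $h(CR^{k+2})\le C\theta(R)$.
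\end{proof}

\subsubsection{Completion of the proof}

The remaining step is a splitting argument of a classical kind; cf.~\cite{Bol}. Let $P=P_{t_*}$, and consider the non-negative kernel
\[
Q(z,\cdot)=P(z,\cdot)-\varepsilon1_{A_0}(z)\mu(\cdot\cap B_0).
\]
Put $\varepsilon'=\varepsilon\mu(A_0)\mu(B_0)$. For $0\le f\le1$,
\[
\mu(Q^{m+1}f)\le\mu(QP^mf)=\mu(f)-\varepsilon\mu(A_0)\mu(1_{B_0}P^mf)\le(1-\varepsilon')\mu(f)+r(mt_*).
\]
Hence, for $n=m(m+1)$, one has $\mu(Q^n1)\le(1-\varepsilon')^m+r(mt_*)/\varepsilon'$.

Let $\nu$ be $\mu$ conditioned on $B_0$. The identity $P^n=Q^n+\sum_{l<n}Q^l(P-Q)P^{n-l-1}$ shows that $P^{2n}(z,\cdot)$ is the sum of a measure of mass $Q^n1(z)$ and a non-negative combination of the measures $\nu P^j$, $j\ge n$. Each of the latter is within $Cr(nt_*)$ of $\mu$ in total variation. Therefore
\[
\beta(2nt_*)\le\mu(Q^n1)+Cr(nt_*)\le(1-\varepsilon')^m+Cr(mt_*).
\]
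Since $\beta$ is non-increasing, Lemma~\ref{l:decay} finishes the proof, after a decrease of the exponent. \qed

\section{Hard balls with one thermostatted particle}\label{s:balls}

\subsection{The model}

We return to the setting of Section~\ref{s:overview}. If balls $i$ and $j$ touch and $n$ is the unit vector from $x_i$ to $x_j$, then
\[
v_i'=v_i-p,\qquad v_j'=v_j+p,\qquad p=\bigl((v_i-v_j)\cdot n\bigr)n .
\]
Thus the two balls exchange their velocity components along $n$. On $\R^{dN}$ this map is an orthogonal reflection.

A finite piece of trajectory is \emph{regular} if its endpoints lie in $M$ and it has finitely many contacts, each of which involves a single pair and has $p\neq0$. Regularity is an open condition. Along a regular piece, the flow $\Phi_t$ is an analytic, volume-preserving local diffeomorphism. By Alexander's theorem \cite{Ale}, \cite[Section~4.2]{CIP}, there is a set $M_0\subset M$ of full measure whose trajectories exist for all times and are regular between any two non-collision times. The flow preserves Lebesgue measure and $H$.

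Let $K$ be the kernel \eqref{e:kick}, and let $\Pi$ be integration in $v_1$ against the standard Gaussian measure $\gamma$. Both the flow and $K$ preserve $\mu$, so the process is well defined from almost every state. The Hermite expansion in $v_1$ gives \eqref{e:K} with $\kappa=1-a$.

Following \cite{BBK}, call $\sigma$ \emph{critical} if some configuration with $g\ge0$ carries a balanced stress. This means that there are weights $s_{ij}\ge0$ on the touching pairs, not all zero, such that $\sum s_{ij}\nabla g_{ij}=0$. Let $\mathcal S$ be the set of critical diameters. Appendix~\ref{s:app} proves the following facts.
\begin{itemize}
\item[(G1)] $\mathcal S$ is a finite subset of $[1/N,1/2)$.
\item[(G2)] If $\sigma\notin\mathcal S$, there is $m_0$ such that every regular piece whose path in configuration space has length at most $1$ contains at most $m_0$ collisions.
\item[(G3)] For every $\sigma$, the set $\Omega\cap\{g\ge\varepsilon\}$ is path-connected when $\varepsilon>0$ is small.
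\end{itemize}

\subsection{Verification of the conditions}

Both conditions follow from one inequality for pseudometrics. Write $y^\xi$ for the state $y$ with $v_1$ replaced by $\xi$.

\begin{dfn}
A bounded Borel pseudometric $\rho$ on $M$ is \emph{admissible} if
\begin{equation}\label{e:adm}
\rho(y,y')\le2\rho(\Phi_ty,\Phi_ty')
\end{equation}
whenever $y,y'\in M_0$, $|t|\le1$, and $t$ is not a collision time for either state. Its \emph{cost} $\cN\ge0$ is given by
\[
\cN^2=\iint\rho(y,y^\xi)^2\,\gamma(\mathrm d\xi)\,\mu(\mathrm dy).
\]
\end{dfn}

Fix $x_*\in\Omega$ and a small ball $B_*$ centred at $(x_*,0)$. We choose it so that all states in the doubled ball $2B_*$ have $|v|\le1$ and keep $g\ge g(x_*)/2$ for $|t|\le1$. Let $\varphi(y)$ be the Lebesgue average of $\rho(y,\cdot)$ over $B_*$. Then
\begin{equation}\label{e:phi}
|\varphi(y)-\varphi(y')|\le\rho(y,y')\le\varphi(y)+\varphi(y').
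\end{equation}

\begin{prop}\label{p:key}
There is $C$ such that, for every admissible $\rho$ and all $R\ge2$,
\[
\int_{\{|v|\le R,\ g\ge1/R\}}\varphi^2\dd\mu\le R^C\cN^2 .
\]
If $\sigma\notin\mathcal S$, the same bound holds for the integral over $\{|v|\le R\}$.
\end{prop}

The proof is given in Section~\ref{s:control}. We first draw the consequences.

\begin{lem}\label{l:c1}
Condition~\ref{c:1} holds with $\theta(R)=1/R$ for every $\sigma$, and with $\theta(R)=e^{-R/2}$ if $\sigma\notin\mathcal S$.
\end{lem}

\begin{proof}
Let $f$ be bounded and Borel. For $y\in M_0$, let $F(y)\in L^2(\R,e^{-|s|}\mathrm ds)$ be the function $s\mapsto f(\Phi_sy)$, and put $F=0$ off $M_0$. The pseudometric $\rho(y,y')=|F(y)-F(y')|$ is admissible because $e^{1/2}<2$. Its cost is $\cN(f)$. By invariance of $\mu$ and \eqref{e:phi},
\[
4\|f-\mu(f)\|^2=\iint\rho^2\dd\mu\dd\mu\le4\int\varphi^2\dd\mu .
\]
Now apply Proposition~\ref{p:key}. Outside its domain of integration, use $\varphi\le C\|f\|_\infty$ together with $\mu(g<1/R)\le C/R$ and $\mu(|v|>R)\le Ce^{-R}$.
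\end{proof}

\begin{lem}\label{l:c2}
Condition~\ref{c:2} holds for every $\sigma$.
\end{lem}

\begin{proof}
Let $T_w$ add $w\in\R^d$ to $v_1$. A \emph{word} is a finite composition of kicks $T_w$ and flow maps $\Phi_t$. It is \emph{forward} if all its durations are non-negative. It is \emph{regular at $z$} if all its flow pieces, starting from $z$, are regular; it is then a local diffeomorphism near $z$.

\paragraph{Step 1. Full rank with both time directions.}
Write $y\sim y'$ if a word of total duration zero, regular at $y$, maps $y$ to $y'$. Such a word has the form
\begin{equation}\label{e:word}
\Phi_{-t_n}T_{w_n}\Phi_{t_n-t_{n-1}}\cdots T_{w_1}\Phi_{t_1},\qquad t_l\in\R .
\end{equation}
This is an equivalence relation, and it is a countable union of compact sets. The pseudometric $\rho=1_{\{y\not\sim y'\}}$ is admissible and has cost zero. By Proposition~\ref{p:key}, the class of some $z$ has positive measure. By Sard's theorem, there are $n$ and parameters $(t_l,w_l)$ at which the image of $z$ under \eqref{e:word} has a surjective differential with respect to the parameters. Each partial derivative is a vector of $E_1$, transported from one of the kicks to the endpoint. For the derivative in $t_l$, this vector is the difference of the free-flight fields before and after the kick, namely $(-w_l,0)\in E_1$.

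\paragraph{Step 2. Removing the backward pieces.}
Let $E(z)$ be the span of the spaces $DG(z)^{-1}E_1$, where $G$ runs over the forward words regular at $z$, including the identity. Then $\dim E$ is lower semicontinuous, and $DG(z)^{-1}E(Gz)\subset E(z)$ for each such $G$. So $\dim E$ does not increase along the process, and by stationarity it is almost surely constant in time. Lemmas~\ref{l:decay} and~\ref{l:c1} show that it is constant on a set $\mathcal G$ of full measure. Consequently a kick, or a regular flow piece in either time direction, transports $E$ exactly whenever its two endpoints lie in $\mathcal G$.

Perturb the point $z$ of Step~1 so that all intermediate states of \eqref{e:word} lie in $\mathcal G$ and the differential remains surjective. All partial derivatives then belong to the space $E$ at the endpoint. Hence $E=\R^{2dN}$ on $\mathcal G$.

\paragraph{Step 3. One forward trajectory of full rank.}
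Given $z_0$ and a forward word regular at $z_0$, let $W$ be the span of the copies of $E_1$ transported to the endpoint from all the junctions of the word, both ends included. Choose $z_0$ and the word so that $\dim W$ is maximal. After perturbing $z_0$, we may assume that the endpoint $z$ lies in $\mathcal G$. If $G$ is a forward word regular at $z$, the space attached to the concatenated word contains $DG(z)W+E_1$. Maximality forces $E_1\subset DG(z)W$. Thus $W\supset E(z)=\R^{2dN}$.

Add short free flights at both ends, merge simultaneous kicks, and insert two zero kicks at distinct times just after each junction. The velocity directions at two times of one free flight span $E_1$. We therefore obtain an initial state, times $0<t_1<\dots<t_n<t_*$ and increments $w_1,\dots,w_n$ for which the trajectory is regular and the state at time $t_*$ is a submersive function of $(w_1,\dots,w_n)$.

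For the process started nearby, the event of exactly $n$ kicks in $[0,t_*]$ has a density in $(t_l,w_l)$ that is bounded below near these values. Apply the inverse function theorem in $w$, with the initial state and the times as parameters. It shows that $P_{t_*}(y,\cdot)$ dominates a fixed multiple of Lebesgue measure on a fixed ball, for almost every $y$ near the initial state.
\end{proof}

\begin{proof}[Proof of the Theorem of Section~\ref{s:overview}]
The bounds on $\beta$ follow from Theorem~\ref{t:abstract}, Lemmas~\ref{l:c1} and~\ref{l:c2}, and (G1). The distance $\|P_t(z,\cdot)-\mu\|_{\var}$ is non-increasing in $t$, so it tends to zero almost everywhere. Dominated convergence gives the rest of~(a). For~(b), take $V(z)=C\sum_{n\ge1}e^{cn^\alpha/2}\|P_n(z,\cdot)-\mu\|_{\var}$ and halve $c$.
\end{proof}

\subsection{Controllability of the deterministic gas}\label{s:control}

We now prove Proposition~\ref{p:key}. Fix an admissible $\rho$; no constant below depends on it. The parameters $R$ and $L$ are larger than a fixed constant, so constant factors can be absorbed into their powers. Identities involving the flow are meant almost everywhere. This is harmless, since all the maps we use preserve volume.

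Let $\cT$ be a set of pairs, and let $\cK$ be the set of balls that occur in them. The connected components of the graph $(\cK,\cT)$ are called \emph{clusters}. Define
\begin{align*}
G(\cT,R)&=\{z\in M:\ |v|\le R,\ g_{ij}\ge1/R\text{ for all }ij\notin\cT\},\\
\Sigma(\cT,R)&=\{z\in G(\cT,R):\ v_i=v_j\text{ for all }ij\in\cT\}.
\end{align*}
We prove, by induction on $|\cT|$, that
\begin{equation}\label{e:P}
\int_{G(\cT,R)}\varphi^2\dd\mu\le R^C\cN^2\qquad\text{for all }R\ge2 .
\end{equation}
The two assertions of the proposition are the cases where $\cT$ is empty and where $\cT$ contains all pairs. \emph{Whenever $\cT\neq\emptyset$, we assume that $\sigma\notin\mathcal S$ and that \eqref{e:P} is known for all proper subsets of $\cT$.} In that case, averaging \eqref{e:adm} over $y'\in B_*$ and using \eqref{e:phi} and \eqref{e:P} for the empty set gives
\begin{equation}\label{e:flow}
\varphi(y)\le2\varphi(\Phi_ty)+C\cN,\qquad|t|\le1 .
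\end{equation}
We shall also use the following consequence of the conservation laws.
\begin{itemize}
\item[(C)] As long as a cluster $\cC$ collides with no outside ball, its mean velocity $\bar v$ and the sum $\sum_{l\in\cC}|v_l-\bar v|^2$ are constant. The square root of this sum is comparable to the largest relative speed of a pair of $\cT$ in $\cC$.
\end{itemize}

\subsubsection{Free balls}

For a function $u$ on $M$, put $\|u\|_{z,\delta}^2=e^{-H(z)}\int_{B(z,\delta)}u(y)^2\dd y$. If $|v|\le L$ and $\delta\le1/L$, this is comparable to $\int_{B(z,\delta)}u^2\dd\mu$.

\begin{dfn}
Let $z\in M$ have $|v|\le L$. A set $J$ of balls is \emph{$L$-free at $z$} if all gaps involving a ball of $J$ are at least $10/L$ and
\[
\|\rho(\cdot,\cdot+b)\|_{z,1/L}\le L\cN\qquad\text{for all }b\in E_J,\ |b|\le1/L .
\]
The state $z$ is \emph{$L$-settled} if $\|\varphi\|_{z,1/L}\le L\cN$.
\end{dfn}

Both properties persist when $L$ increases. Subsets of an $L$-free set are $L$-free. By the triangle inequality, the union of two $L$-free sets is $2L$-free.

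\begin{lem}[Transport]\label{l:transport}
Let $z=z_0,\dots,z_q=z'$ be states with $q\le L^{C}$, $H(z_l)\le H(z)+C$, and increments $z_{l+1}-z_l\in E_J$ of norm at most $1/L$. Suppose that $J$ is $L$-free at $z_0,\dots,z_{q-1}$. Then:
\begin{itemize}
\item[(i)] $\|\rho(\cdot,\cdot+z'-z)\|_{z,1/L}\le L^{C}\cN$;
\item[(ii)] if $z'$ is $L$-settled, then $z$ is $L^C$-settled;
\item[(iii)] if a ball is $L$-free at $z'$ and its gaps at $z$ are at least $1/L$, then it is $L^C$-free at $z$.
\end{itemize}
\end{lem}

\begin{proof}
Summing over the steps gives (i), since $e^{-H(z)}\le Ce^{-H(z_l)}$. Then (ii) follows from \eqref{e:phi}. For (iii), put $b'=z'-z$ and use
\[
\rho(y,y+b)\le\rho(y,y+b')+\rho(y+b',y+b'+b)+\rho(y+b,y+b+b')
\]
with $y\in B(z,1/(10L))$ and $|b|\le1/(10L)$.
\end{proof}

\begin{lem}\label{l:one}
If $|v|\le L$ and the gaps of ball $1$ at $z$ are at least $1/L$, then ball $1$ is $L^C$-free at $z$.
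\end{lem}

\begin{proof}
We have $(T_wy)^\xi=y^\xi$. If $|w|\le1/L$, then $T_w$ changes the density of $\mu$ by a bounded factor on $\{|v|\le2L\}$. The triangle inequality through $y^\xi$ therefore gives
\begin{equation}\label{e:kickcost}
\int_{\{|v|\le2L\}}\rho(y,T_wy)^2\dd\mu\le C\cN^2,\qquad|w|\le1/L .
\end{equation}
Let $t=L^{-3}$, $|w|\le L^{-2}$ and $b_w=(-tw,w)\in E_1$. For $y\in B(z,L^{-2})$, ball 1 has no collision during $[0,t]$, whether we start from $y$ or from $y+b_w$. The other balls thus have the same motion in both cases, and $\Phi_t(y+b_w)=T_w\Phi_ty$. By \eqref{e:adm} and \eqref{e:kickcost}, $\|\rho(\cdot,\cdot+b_w)\|_{z,L^{-2}}\le C\cN$. Finally, every $b\in E_1$ with $|b|\le L^{-6}$ equals $b_w+(0,w')$ with $|w|,|w'|\le2L^{-3}$.
\end{proof}

\subsubsection{Passing control through a collision}\label{s:collision}

On the torus, a group of balls can always be translated rigidly until it meets another ball. A similar translation, towards a wall, is used in \cite{Smi}. We need the first contact to be isolated.

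\begin{lem}[Approach]\label{l:approach}
Let $z\in\Sigma(\cT,R)$, and let $J$ be a non-empty proper set of balls that is disjoint from $\cK$. There is a path of bounded length in $\Sigma(\cT,R^4)$ that starts at $z$ and changes only the positions of $J$, with the following property. At its end, some $i\in J$ and $j\notin J$ have gap $R^{-3}$, and every other pair outside $\cT$ has gap at least $1/(20R)$.
\end{lem}

\begin{proof}
Choose $i\in J$ and $j\notin J$ with the smallest gap, and let $n$ be the direction of a shortest segment from $x_i$ to $x_j$. Translate $J$ along $n$ until $g_{ij}=\varepsilon:=1/(4R)$. All gaps between $J$ and its complement stay at least $\varepsilon$. Then move ball $i$ alone along $n$ until $g_{ij}=R^{-3}$. Its gaps to the rest of $J$ stay above $1/R-\varepsilon$.

It remains to consider a lift $x_k$ of a ball outside $J\cup\{j\}$. At the start of the last move, $|x_k-x_i|\ge\ell:=\sigma+\varepsilon$ and $|x_k-x_j|\ge\sigma$. For $0\le s\le\varepsilon$ and $\vartheta=s/\ell$,
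\begin{align*}
|x_k-x_i-sn|^2&=(1-\vartheta)|x_k-x_i|^2+\vartheta|x_k-x_j|^2-\vartheta(1-\vartheta)\ell^2\\
&\ge(\ell-s)^2+s\sigma^2/\ell\ \ge\ \sigma^2+\sigma\varepsilon/2 .
\end{align*}
So this gap stays at least $\varepsilon/5$.
\end{proof}

Assume that $v_j\cdot n\le0$. We continue the path by changing $v_i$ linearly, first to $0$ and then to
\[
u=n+s\omega .
\]
Here $\omega\perp n$ is a unit vector and $s\in[0,C]$. We take $s=0$ if $j\notin\cK$; otherwise $s$ is chosen in Lemma~\ref{l:hit}. If instead $v_j\cdot n>0$, we take $u=-n+s\omega$ and run time backward in all that follows. The arguments are identical, since \eqref{e:adm} and \eqref{e:flow} hold for both signs of $t$.

Call the final state $z'$. The whole path lies in $\Sigma(\cT,R^4)$, has length at most $CR$, and satisfies $H\le H(z)+C$. Put
\[
\nu=(u-v_j)\cdot n\ge1,\qquad T=4R^{-3}.
\]
Let $y\in B(z',R^{-6})$. During $[0,T]$ all balls move by $O(R^{-2})$. So the gaps outside $\cT\cup\{ij\}$ remain at least $1/(40R)$, and only $ij$ and the pairs of $\cT$ can collide. Until $i$ meets $j$, the velocity of $j$ stays within $O(R^{-6})$ of its value at $z'$; if $j\in\cK$, this follows from (C). The tangential motion changes the distance of the two balls by $O(R^2T^2)=O(R^{-4})$. Hence their first collision occurs at a time in $[R^{-5},2R^{-3}]$, with normal $n+O(R^{-2})$ and normal relative speed $\nu+O(1/R)$.

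If $j\notin\cK$, the trajectory of $z'$ has exactly this one collision, and $z'':=\Phi_Tz'$ belongs to $\Sigma(\cT,R^4)$.

\begin{lem}[Collision]\label{l:collision}
Let $j\notin\cK$ and $L\ge R^6$.
\begin{itemize}
\item[(i)] If $\cT\ne\emptyset$ and $z''$ is $L$-settled, then $z'$ is $L^C$-settled.
\item[(ii)] If a ball outside $\cK\cup\{i,j\}$ is $L$-free at $z''$, then it is $L^C$-free at $z'$.
\item[(iii)] If $i$ is $L$-free at $z'$ and one of $i,j$ is $L$-free at $z''$, then $j$ is $L^C$-free at $z'$.
\end{itemize}
\end{lem}

\begin{proof}
\emph{Step 1. Pulling back translations.}
Near $z'$, the map $\Phi_T$ is a product of three maps: the dynamics of $\cK$, a two-body map $\Lambda$ acting on $(z_i,z_j)$, and free flight of the other balls. The collision time is a simple root of a quadratic equation, and the normal speed is at least $1/2$. So $\Lambda^{\pm1}$ are analytic, with derivatives of order at most three bounded by $R^C$, on balls of radius $R^{-C}$. Together with (C), this gives $\delta=L^{-C}$ such that $\Phi_TB(z',\delta)\subset B(z'',1/L)$. Now (i) follows from \eqref{e:flow}.

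Suppose that $k\notin\cK$ is $L$-free at $z''$. For $e\in E_k$ with $|e|\le\delta$, put $S_ey=\Phi_{-T}(\Phi_Ty+e)$. This map preserves volume, and it neither changes nor depends on the variables of $\cK$. By \eqref{e:adm},
\begin{equation}\label{e:Se}
\|\rho(\cdot,S_e\cdot)\|_{z',\delta}\le2L\cN .
\end{equation}
If $k\notin\{i,j\}$, then $S_e$ is the translation by $(e_x-Te_v,e_v)\in E_k$. This proves (ii). From now on $k\in\{i,j\}$.

\smallskip\noindent\emph{Step 2. Tangential variations.}
For $y$ near $z'$, let $t(y)$ and $n(y)$ be the time and the normal of the collision. We claim that for each $w\perp n(y)$ there is $e\in E_k$ with $|e|\le R^C|w|$ such that
\begin{equation}\label{e:tang}
\text{the $E_j$-component of }D\Lambda(y)^{-1}e\text{ is }(-t(y)w,w).
\end{equation}
To see this, we construct two-body trajectories depending on a small parameter $\tau$. They will have the same collision time, the same position of $j$ at that time, and incoming velocity $v_j+\tau w$ for $j$.

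If $k=j$, add $\tau w$ to both the incoming and the outgoing velocity of $j$. The impulse $p$ is unchanged, and so is the trajectory of $i$.

If $k=i$, put $p_\tau=p-\tau w$ and $n_\tau=p_\tau/|p_\tau|$; recall that $|p|\ge1/2$. Let $i$ touch $j$ with normal $n_\tau$. Give it the incoming velocity $v_j+\tau w+p_\tau+q_\tau$, where $q_\tau$ is the projection of $v_i-v_j$ onto $n_\tau^\perp$. The impulse is then $p_\tau$, so the outgoing trajectory of $j$ is unchanged.

In either case, the $\tau$-derivative of the state at time $T$ is the required $e$.

\smallskip\noindent\emph{Step 3. Spanning.}
Let $t_0=t(z')$ and $n_0=n(z')$. Take $\eta=L^{-C}$ much smaller than $\delta/R$, and a unit vector $n_1$ with $|n_1-n_0|=\eta$. Placing ball $i$ initially at $x_j+t(v_j-v_i)-\sigma n$ produces a collision with time $t$ and normal $n$. So there are $b_1,\dots,b_4\in E_i$, of norm at most $\delta/2$, such that the states $z'+b_m$ realize the four values
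\[
(t,n)\in\{t_0,t_0+\eta\}\times\{n_0,n_1\}.
\]
Since $d\ge2$, we have $n_0^\perp+n_1^\perp=\R^d$. Hence every unit vector of $E_j$ is a sum of four vectors $(-tw,w)$, one for each of these values, with $w\perp n$ and $|w|\le C\eta^{-2}$.

For $\mathbf e=(e_0,\dots,e_4)\in E_i\times E_k^4$, let $\Xi_{\mathbf e}$ be the composition of the translation by $e_0$ and the four maps $y\mapsto S_{e_m}(y+b_m)-b_m$. It preserves volume and changes only $(z_i,z_j)$, and $\Xi_0$ is the identity. By \eqref{e:Se} and the freeness of $i$ at $z'$, there is $\delta_1=L^{-C}$ such that
\begin{equation}\label{e:Xi}
\|\rho(\cdot,\Xi_{\mathbf e}\cdot)\|_{z',\delta_1}\le L^C\cN,\qquad|\mathbf e|\le\delta_1 .
\end{equation}
By \eqref{e:tang}, the derivative of $\mathbf e\mapsto\Xi_{\mathbf e}z'$ at $0$ maps onto $E_{\{i,j\}}$ and has a right inverse of norm at most $L^C$. The second derivatives in $(\mathbf e,y)$ are at most $L^C$. Restrict $\mathbf e$ to the orthogonal complement of the kernel and apply the inverse function theorem. We obtain $\delta_2=L^{-C}\le\delta_1$ with the following property. For every $y\in B(z',\delta_2)$, the image of Lebesgue measure on $\{|\mathbf e|\le\delta_1\}$ under $\mathbf e\mapsto\Xi_{\mathbf e}y-y$ is at least $L^{-C}$ times Lebesgue measure on the ball of radius $\delta_2$ in $E_{\{i,j\}}$. Integrating the square of \eqref{e:Xi} in $\mathbf e$ gives
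\[
\int_{b'\in E_{\{i,j\}},\ |b'|\le\delta_2}\|\rho(\cdot,\cdot+b')\|_{z',\delta_2}^2\dd b'\le L^C\cN^2 .
\]
Finally, let $b\in E_j$ with $|b|\le\delta_2/2$, and let $y\in B(z',\delta_2/2)$. Average the inequality
\[
\rho(y,y+b)\le\rho(y,y+b')+\rho\bigl(y+b,(y+b)+(b'-b)\bigr)
\]
over $|b'|\le\delta_2/2$. This proves (iii).
\end{proof}

\subsubsection{Breaking up clusters}

In this part $\cT\neq\emptyset$. Relative motion opens gaps, which allows us to use the induction hypothesis.

\begin{lem}[Opening]\label{l:open}
Let $A\subset\{|v|\le L\}$ be measurable. Suppose that for almost every $y\in A$ there is an interval $I\subset[-1,1]$ of length $1/L$ on which the trajectory of $y$ has these properties:
\begin{itemize}
\item at each time, some pair of $\cT$ has relative speed at least $1/L$;
\item each pair outside $\cT$ has gap at least $1/L$ throughout $I$, or relative speed at least $1/L$ throughout $I$.
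\end{itemize}
Then $\int_A\varphi^2\dd\mu\le L^C\cN^2$.
\end{lem}

\begin{proof}
By (G2), $I$ contains a collision-free interval $I'$ of length $c/L$. Consider a pair with relative speed at least $1/L$ on $I'$. For each of boundedly many relevant lifts, its squared distance is a quadratic polynomial in time with leading coefficient at least $L^{-2}$. So its gap is below $L^{-5}$ on a set of times of measure at most $CL^{-3/2}$. Thus, for at least half of the times $t\in I'$,
\[
\Phi_ty\in G':=\bigcup_{ij\in\cT}G(\cT\setminus\{ij\},L^5).
\]
By \eqref{e:flow} and the invariance of $\mu$,
\[
\int_A\varphi^2\dd\mu\le CL\int_{-1}^1\int_M(1_{G'}\varphi^2)\circ\Phi_t\dd\mu\dd t+C\cN^2\le CL\int_{G'}\varphi^2\dd\mu+C\cN^2 .
\]
The induction hypothesis completes the proof.
\end{proof}

Let $A(L)$ be the set of states in $G(\cT,L)$ at which some pair of $\cT$ has relative speed at least $1/L$. Starting there, the gaps outside $\cT$ stay above $1/(2L)$ for a time $L^{-3}$. By (C), some pair of $\cT$ has relative speed at least $c/L$ at each of these times. Lemma~\ref{l:open}, with $L^3$ in place of $L$, gives
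\begin{equation}\label{e:moving}
\int_{A(L)}\varphi^2\dd\mu\le L^C\cN^2 .
\end{equation}

A cluster without relative motion has to be hit. We must make sure that it does not recoil as a rigid body, and that the incoming ball does not stay attached to it as in Newton's cradle.

\begin{lem}[Hit]\label{l:hit}
In the setting of Section~\ref{s:collision}, let $j\in\cK$. One can choose $s\in[0,C]$ so that $z'$ is $R^C$-settled.
\end{lem}

\begin{proof}
Let $y\in B(z',R^{-6})\cap M_0$, and let $\cC$ be the cluster of $j$. By (G2), there are at most $m_0$ collisions during $[0,T]$. In each of them, the normal is within $O(R^{-2})$ of the direction of that pair at $z'$, and the velocities are $O(R)$. Replacing the true normals by these reference directions therefore changes the velocities by $O(1/R)$.

\smallskip\noindent\emph{Step 1. The cluster acquires internal motion.}
Measure velocity components along $n$, in the frame in which $\cC$ is at rest at $z'$, and neglect errors $O(1/R)$. Ball $i$ starts with component $\nu\ge1$. It collides only with $j$, and each such hit exchanges the two components and lowers that of $i$. After the first hit, its component is therefore at most $0$ at all times.

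Right after the first hit, $j$ has component $\nu$ and the rest of $\cC$ has component $0$. Right after any later hit, $j$ has the previous component of $i$, which is at most $0$. By conservation of momentum, the mean component of $\cC$ is then at least $\nu/N$. So right after every hit, two balls of $\cC$ have velocities differing by at least $1/(2N)$. By (C), at each time in $[2R^{-3},T]$ some pair of $\cT$ has relative speed at least $c$.

\smallskip\noindent\emph{Step 2. Ball $i$ does not stay attached.}
At any time in $[0,T]$, the vector of all velocities is $Wv(z')+O(1/R)$, where $W$ is a product of at most $m_0$ reference reflections. The number of such products is bounded in terms of $N$ and $m_0$. Each reference reflection fixes the vector with $\omega$ in the $i$-th slot and zeros elsewhere, because the only one involving $i$ has normal $n\perp\omega$. Hence
\[
v_i-v_j=s\omega+q_W+O(1/R),
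\]
where $q_W$ does not depend on $s$. The requirement $|s\omega+q_W|\ge1$ excludes an interval of values of $s$ of length at most $2$. So some $s\in[0,C]$ meets it for all $W$. For this $s$, we have $|v_i-v_j|\ge1/2$ throughout $[0,T]$.

All other gaps outside $\cT$ stay above $1/(40R)$. Lemma~\ref{l:open} now applies to $A=B(z',R^{-6})$, with $L=R^4$ and $I\subset[2R^{-3},T]$.
\end{proof}

\subsubsection{Completion of the proof}

The next lemma is the core of the argument. It counts the free balls without prescribing which they are.

\begin{lem}[Growth]\label{l:growth}
Suppose that $1\notin\cK$. For each $l\in\{1,\dots,N\}$ there is $C_l$ such that, for all large $R$, every $z\in\Sigma(\cT,R)$ has at least one of the following properties:
\begin{itemize}
\item[(A)] some set of $l$ balls outside $\cK$ is $R^{C_l}$-free at $z$;
\item[(B)] $\cT\neq\emptyset$ and $z$ is $R^{C_l}$-settled.
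\end{itemize}
\end{lem}

\begin{proof}
The case $l=1$ is Lemma~\ref{l:one}. Assume the statement for some $l<N$, and apply it with $R^4$ in place of $R$. Then every point of $\Sigma(\cT,R^4)$ satisfies (A) or (B) with a common parameter $L=R^C\ge R^6$.

Let $z\in\Sigma(\cT,R)$. If (B) holds at $z$, there is nothing to prove. Otherwise, let $J$ be a set of $l$ balls outside $\cK$ that is $L$-free at $z$. Call a state \emph{$L'$-good} if some ball outside $J\cup\cK$ is $L'$-free there, or if $\cT\ne\emptyset$ and the state is $L'$-settled. It suffices to show that $z$ is $L^C$-good.

Take the path from $z$ to $z'$ constructed in Section~\ref{s:collision}, and divide it into at most $L^C$ steps of length at most $1/L$. At a subdivision point that is not $L$-good, (A) holds and its free set can only be $J$. So if some subdivision point is $L$-good, then $J$ is $L$-free at all points before the first such one. Lemma~\ref{l:transport} then shows that $z$ is $L^C$-good.

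Otherwise $J$ is $L$-free at every subdivision point, including $z'$. We show that $z'$ is $L^C$-good. If $j\in\cK$, this is Lemma~\ref{l:hit}. If $j\notin\cK$, apply the alternative to $z''\in\Sigma(\cT,R^4)$. There are three cases.
\begin{itemize}
\item Property (B) holds at $z''$. Then Lemma~\ref{l:collision}(i) applies.
\item The free set at $z''$ contains a ball outside $J\cup\{j\}$. Then Lemma~\ref{l:collision}(ii) applies.
\item The free set at $z''$ consists of $l$ of the $l+1$ balls of $J\cup\{j\}$. Then it contains $i$ or $j$, and Lemma~\ref{l:collision}(iii) shows that $j$ is $L^C$-free at $z'$.
\end{itemize}
Finally, subdivide the path more finely, according to the new parameter $L^C$. The set $J$ is $2L$-free at every point of the path, since each such point is within $1/(2L)$ of a subdivision point if the original steps are taken short enough; a further fixed factor in $L$ absorbs the change of weight. Lemma~\ref{l:transport} then carries the conclusion from $z'$ back to $z$.
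\end{proof}

We can now prove \eqref{e:P}.

\paragraph{Case 1. $\cT=\emptyset$.}
By Lemma~\ref{l:growth} with $l=N$, the set of all balls is $L$-free at every point of $G(\emptyset,R)$, where $L=R^C$. Let $z\in G(\emptyset,R)$ and $\tilde z\in2B_*$. Join them by scaling $v$ to zero, moving $x$ to $x_*$ within $\{g\ge1/R\}$ as (G3) allows, and then following the segment to $\tilde z$. Along this path $H\le H(z)+C$.

Choose a chain on the path from $z$ to $\tilde z$ with steps of length at most $1/L$ and with as few points as possible. Its non-consecutive points are more than $1/L$ apart, so it has at most $L^C$ points. Lemma~\ref{l:transport}(i) gives
\[
\|\rho(\cdot,\cdot+\tilde z-z)\|_{z,1/L}\le L^C\cN .
\]
Integrating the square over $\tilde z\in2B_*$ shows that $\|\varphi\|_{z,1/L}\le L^C\cN$. Covering $G(\emptyset,R)$ by at most $L^C$ such balls proves \eqref{e:P}.

\paragraph{Case 2. $\cT\neq\emptyset$.}
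We first show that every $z\in\Sigma(\cT,R)$ is $L$-settled, with $L=R^C$. If $1\notin\cK$, this is Lemma~\ref{l:growth} with $l=N$, for which (A) is impossible. If $1\in\cK$, take $|w|=1/R$. Then $T_wB(z,R^{-2})\subset A(2R)$, and the claim follows from
\[
\varphi(y)\le\rho(y,T_wy)+\varphi(T_wy),
\]
together with \eqref{e:kickcost} and \eqref{e:moving}.

By a covering argument, the integral of $\varphi^2$ over the $1/(2L)$-neighbourhood of $\Sigma(\cT,R)$ in $M$ is at most $L^C\cN^2$. A state of $G(\cT,R)$ outside this neighbourhood belongs to $A(CL)$; otherwise, replacing the velocities in each cluster by their mean would move it into $\Sigma(\cT,R)$ by less than $1/(2L)$. So \eqref{e:moving} bounds the rest of the integral. This proves \eqref{e:P} and Proposition~\ref{p:key}. \qed

\appendix
\section{Geometry of the configuration space}\label{s:app}

\paragraph{Proof of (G1).}
Represent the centres by points of $[0,1]^d$. A possible contact is described by a function $q(x)=|x_j-x_i+m|^2$ with $m\in\{-1,0,1\}^d$. For each non-empty family of such functions, consider the triples $(x,\sigma,s)$ satisfying
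\[
q(x)=\sigma^2\ \text{ for all $q$ in the family},\qquad s_q\ge0,\qquad\sum s_q=1,\qquad\sum s_q\nabla q(x)=0 .
\]
This set is semialgebraic. It therefore has finitely many components, each connected by piecewise $C^1$ paths \cite[Chapter~2]{BCR}. Along such a path, $(\sigma^2)'=\sum s_q\nabla q\cdot x'=0$. So only finitely many $\sigma$ occur.

If $N\sigma<1$, no cycle of touching balls winds around the torus, and each component of the contact graph lifts to $\R^d$. Dilating these components increases every contact distance to first order. This rules out a balanced stress. \qed

\paragraph{Proof of (G2).}
We use the local theorem of Burago, Ferleger and Kononenko \cite{BFK}, in its Euclidean form. Consider the billiard in the complement of finitely many convex sets $B_q$ with smooth boundaries. Suppose that it is non-degenerate at $x$: for all $y$ in the table near $x$, and every subfamily with non-empty intersection,
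\[
\operatorname{dist}\Bigl(y,\bigcap B_q\Bigr)\le C\max_q\operatorname{dist}(y,B_q).
\]
Then $x$ has a neighbourhood in which every trajectory makes a uniformly bounded number of collisions before leaving it.

Near $x\in\overline\Omega$, lift the configuration space to $\R^{dN}$. The relevant sets are the convex cylinders $B_q=\{q\le\sigma^2\}$ whose boundaries contain $x$. If $\sigma\notin\mathcal S$, the origin is not in the convex hull of their gradients at $x$. Hence some direction strictly decreases all these $q$, and the cylinders contain a common ball $\{|\cdot-p|\le r\}$.

Let $y$ be near $x$ and within distance $h$ of each cylinder in a subfamily. By convexity, $(ry+hp)/(r+h)$ lies in all of them, and it is within $Ch$ of $y$. So the billiard is non-degenerate at $x$. Compactness of $\overline\Omega$ gives (G2). \qed

\paragraph{Proof of (G3).}
Realize $\R/\mathbb Z$ piecewise linearly as the boundary of a square. Then $\Omega$ is semialgebraic, and $g\colon\Omega\to(0,\infty)$ is a continuous semialgebraic function. Hardt's theorem \cite[Section~9.3]{BCR} states that such a function is a trivial fibration over each open interval of some finite partition of its target. In particular, $g$ is trivial over some interval $(0,\varepsilon_0)$. For $\varepsilon<\varepsilon_0$, the path-connected set $\Omega$ therefore retracts onto $\Omega\cap\{g\ge\varepsilon\}$. \qed

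\begin{thebibliography}{99}
\small
\bibitem{AKSS} A.~Agrachev, S.~Kuksin, A.~Sarychev, A.~Shirikyan. On finite-dimensional projections of distributions for solutions of randomly forced 2D Navier--Stokes equations. \emph{Ann. Inst. H. Poincar\'e Probab. Statist.} 43 (2007).
\bibitem{AAMN} D.~Albritton, S.~Armstrong, J.-C.~Mourrat, M.~Novack. Variational methods for the kinetic Fokker--Planck equation. \emph{Anal. PDE} 17 (2024).
\bibitem{Ale} R.~K.~Alexander. \emph{The infinite hard-sphere system}. PhD thesis, Berkeley, 1975.
\bibitem{And} H.~C.~Andersen. Molecular dynamics simulations at constant pressure and/or temperature. \emph{J. Chem. Phys.} 72 (1980).
\bibitem{BBK} Y.~Baryshnikov, P.~Bubenik, M.~Kahle. Min-type Morse theory for configuration spaces of hard spheres. \emph{Int. Math. Res. Not.} 2014, 2577--2592.
\bibitem{BL} P.~G.~Bergmann, J.~L.~Lebowitz. New approach to nonequilibrium processes. \emph{Phys. Rev.} 99 (1955).
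\bibitem{BCR} J.~Bochnak, M.~Coste, M.-F.~Roy. \emph{Real Algebraic Geometry}. Springer, 1998.
\bibitem{Bol} E.~Bolthausen. The Berry--Esseen theorem for strongly mixing Harris recurrent Markov chains. \emph{Z. Wahrsch. Verw. Gebiete} 60 (1982).
\bibitem{BE} N.~Bou-Rabee, A.~Eberle. Couplings for Andersen dynamics. arXiv:2009.14239.
\bibitem{BFK} D.~Burago, S.~Ferleger, A.~Kononenko. Uniform estimates on the number of collisions in semi-dispersing billiards. \emph{Ann. of Math.} 147 (1998), 695--708.
\bibitem{CCL} G.~Canestrari, S.~Chen, C.~Liverani. Sinai billiards and the Lorentz gas in dimension three. arXiv:2612.34990.
\bibitem{CIP} C.~Cercignani, R.~Illner, M.~Pulvirenti. \emph{The Mathematical Theory of Dilute Gases}. Springer, 1994.
\bibitem{CEHR} N.~Cuneo, J.-P.~Eckmann, M.~Hairer, L.~Rey-Bellet. Non-equilibrium steady states for networks of oscillators. \emph{Electron. J. Probab.} 23 (2018).
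\bibitem{DL} M.~F.~Demers, C.~Liverani. Recent progress in the application of transfer operators to dispersing billiards. arXiv:2606.10155.
\bibitem{DS} P.~Diaconis, L.~Saloff-Coste. Comparison theorems for reversible Markov chains. \emph{Ann. Appl. Probab.} 3 (1993).
\bibitem{DFZ} H.~Du, Q.~Feng, L.~Zhu. Sharp hypocoercive convergence estimates for underdamped Langevin dynamics with specular reflection. arXiv:2608.17022.
\bibitem{EL} W.~E, D.~Li. The Andersen thermostat in molecular dynamics. \emph{Comm. Pure Appl. Math.} 61 (2008).
\bibitem{EJ} J.-P.~Eckmann, P.~Jacquet. Controllability for chains of dynamical scatterers. \emph{Nonlinearity} 20 (2007).
\bibitem{GW} M.~Grothaus, F.-Y.~Wang. Weak Poincar\'e inequalities for convergence rate of degenerate diffusion processes. \emph{Ann. Probab.} 47 (2019).
\bibitem{Kre} A.~J.~Krener. A generalization of Chow's theorem and the bang-bang theorem to nonlinear control problems. \emph{SIAM J. Control} 12 (1974).
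\bibitem{LM15} A.~A.~Lykov, V.~A.~Malyshev. Liouville ergodicity of linear multi-particle Hamiltonian system with one marked particle velocity flips. arXiv:1503.04531.
\bibitem{LM17} A.~A.~Lykov, V.~A.~Malyshev. Convergence to equilibrium for many particle systems. arXiv:1705.06050.
\bibitem{LM18} A.~A.~Lykov, V.~A.~Malyshev. Convergence to equilibrium due to collisions with external particles. arXiv:1812.08242.
\bibitem{MNR} L.~Mertz, V.~Nersesyan, M.~Rissel. Exponential mixing of constrained random dynamical systems via controllability conditions. arXiv preprint, 2024.
\bibitem{RW} M.~R\"ockner, F.-Y.~Wang. Weak Poincar\'e inequalities and $L^2$-convergence rates of Markov semigroups. \emph{J. Funct. Anal.} 185 (2001).
\bibitem{Sh} A.~Shirikyan. Controllability implies mixing. I. Convergence in the total variation metric. \emph{Russian Math. Surveys} 72 (2017).
\bibitem{Sim} N.~Sim\'anyi. Singularities and non-hyperbolic manifolds do not coincide. \emph{Nonlinearity} 26 (2013).
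\bibitem{Sinai} Ya.~G.~Sinai. Dynamical systems with elastic reflections. \emph{Russian Math. Surveys} 25 (1970).
\bibitem{Smi} G.~Smirnov. First integrals of dense hard-ball gases. arXiv:2608.29694.
\bibitem{Yar} T.~Yarmola. Sub-exponential mixing of random billiards driven by thermostats. arXiv:1301.4146.
\end{thebibliography}
\end{document}
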